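\documentclass[a4paper,12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage{fullpage}
\usepackage[english]{babel}
\usepackage{indentfirst}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\title{On the Stechkin--Ul'yanov uniqueness problem for rearranged Vilenkin and trigonometric systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Stechkin and Ul'yanov asked whether Cantor's uniqueness theorem survives a rearrangement of the trigonometric system. We show that it does not, and that it also fails after a rearrangement of the Walsh system or of any other Vilenkin system, bounded or unbounded. In each case a non-zero series converges to zero at every point. The rearrangement merely interlaces two increasing sequences, and the rearranged system still satisfies the Littlewood--Paley--Rubio de Francia inequality.
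\end{abstract}

\section{Introduction}

Let $\tau$ be a permutation of $\Z_+=\{0,1,2,\ldots\}$, and assume that
$$
\sum_{n=0}^\infty \big(a_{\tau(n)}\cos \tau(n)x+b_{\tau(n)}\sin\tau(n)x\big)=0\qquad\text{for every } x,
$$
where $b_0=0$. If $\tau$ is the identity, then all coefficients vanish by Cantor's theorem of 1870 (see \cite[Ch.~IX]{Zyg}). The question whether this is true for every $\tau$ goes back to Stechkin and Ul'yanov \cite{SU}. Cantor's theorem also holds for the Walsh and Vilenkin systems in their standard order \cite{Vil,Fine}, and the same question arises for them. To our knowledge, it has been open for all these systems. We answer it in the negative, beginning with Vilenkin systems, for which the construction is exact.

We use the notation of \cite{Ts}. Take any sequence of integers $p_j\ge2$, not necessarily bounded, and put
$$
G=\prod_{j=1}^\infty\Z_{p_j},\qquad m_0=1,\quad m_j=p_1\cdots p_j,\qquad r_j(x)=e^{2\pi i x_j/p_j}.
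$$
For $n=\sum_j\alpha_jm_{j-1}$ with $0\le\alpha_j<p_j$, the $n$th Vilenkin function is $w_n=\prod_j r_j^{\alpha_j}$. The choice $p_j\equiv2$ gives the Walsh system. We work on the group $G$; convergence everywhere on $G$ implies convergence everywhere in the usual model on $[0,1)$. By $\E_j$ we mean the conditional expectation with respect to the first $j$ coordinates, and $\Delta_j=\E_j-\E_{j-1}$. The functions of the first $j$ coordinates are exactly the polynomials with spectrum in $[0,m_j)$.

The $L^p$ theory of these systems is parallel to the trigonometric one. In particular, if $\tau$ is the identity, then for pairwise disjoint intervals $I_s\subset\Z_+$ we have
\begin{equation}\label{rdf}
\Big\|\Big(\sum_s\Big|\sum_{n\in I_s}\widehat f(\tau(n))\,w_{\tau(n)}\Big|^2\Big)^{1/2}\Big\|_p\le C_p\|f\|_p,\qquad 2\le p<\infty.
\end{equation}
This analogue of Rubio de Francia's inequality \cite{RdF} is due to Osipov \cite{Osip} for the Walsh system and to Tselishchev for bounded \cite{Ts} and unbounded \cite{Ts2} Vilenkin systems. Our permutations destroy uniqueness but preserve \eqref{rdf}.

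Given $\Lambda\subset\Z_+$, we call a permutation $\tau$ a \emph{shuffle along} $\Lambda$ if the sequence $\tau(0),\tau(1),\ldots$ lists the elements of $\Lambda$ in increasing order and also lists the elements of $\Z_+\setminus\Lambda$ in increasing order. We fix two non-decreasing functions $\psi,\omega\colon[0,\infty)\to[0,\infty)$ such that
$$
\psi(t)=o(t^2)\ \text{ as } t\to0,\qquad \omega(R)\to\infty\ \text{ as } R\to\infty .
$$

\begin{theorem}\label{th1}
For every Vilenkin system there exist a set $\Lambda\subset\Z_+$, a shuffle $\tau$ along $\Lambda$ and numbers $c_n$ with $c_0\ne0$ such that
$$
\sum_{n=0}^\infty c_{\tau(n)}w_{\tau(n)}(x)=0\qquad\text{for every }x\in G.
$$
They can be chosen with the following additional properties:
\begin{enumerate}
\item[\rm(a)] $\sum_n\psi(|c_n|)<\infty$, and for the Walsh system the numbers $c_n$ are real;
\item[\rm(b)] $\#(\Lambda\cap[0,R])\le\omega(R)$ for all $R\ge0$;
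\item[\rm(c)] the system $\{w_{\tau(n)}\}$ is a basis in $L^p$ for $1<p<\infty$ and satisfies \eqref{rdf}.
\end{enumerate}
\end{theorem}

In Section 4 we prove the same theorem for the trigonometric system, with a real cosine series as the counterexample. This settles the problem in its original form.

Two increasing sequences cannot be replaced with one, because of Cantor's theorem. The condition on $\psi$ is also sharp: if $\sum|c_n|^2<\infty$, then the series converges in $L^2$ in any order, and its sum determines the coefficients. Taking $\psi(t)=t^2/\log(1/t)$ for small $t$, we get coefficients in $\ell^p$ for all $p>2$.

The closest earlier result we know is due to Kozma and Olevski\u{\i} \cite{KO}. They constructed a non-zero trigonometric series, with coefficients tending to zero, for which a \emph{subsequence} of the ordinary partial sums converges to zero everywhere. We use their idea that a partial sum of a function can be very small on the support of that function. In the opposite direction, Plotnikov \cite{Plot} found rearrangements of the trigonometric system that have uniqueness sets of positive measure.

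Our task is to control \emph{all} partial sums. The series is built as a martingale $T_k$ with decreasing supports. While the terms of $T_k$ are being written down, we insert in advance a few terms of $T_{k+1}$, which form a random walk. The function $T_{k+1}$ is supported where this walk cancels the terms of $T_k$ as they arrive. Lemma \ref{lem2} below shows that these requirements are compatible and that all new coefficients can be made small.

\section{Auxiliary statements}

Fix an integer $L\ge1$ and a number $0<\eps\le1/8$. Put $\sigma=\eps/(60\sqrt L)$, take an integer $d\ge9\sigma^{-2}$, and let $N=Ld$. Let $H$ be a product of $N$ non-trivial closed subgroups of the unit circle, with its Haar probability measure and coordinate characters $z_1,\ldots,z_N$. In Lemmas \ref{lem1} and \ref{lem2}, the constants implied by $\lesssim$ depend only on $L$ and $\eps$, and not on $d$ or $H$.

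The functions $\zeta_i=\operatorname{Re}z_i/\|\operatorname{Re}z_i\|_2$ are independent, have mean $0$ and variance $1$, and satisfy $|\zeta_i|\le\sqrt2$. We set
$$
g_i=\frac{\sigma}{\sqrt d}\,(\zeta_1+\ldots+\zeta_i),\quad 0\le i\le N,\qquad h_t=g_{td}-g_{(t-1)d},\quad 1\le t\le L,
$$
$$
B=\{z\in H:\ |g_i(z)-i/d|\le\eps\ \text{ for all } i\}.
$$
On the set $B$ we have
\begin{equation}\label{tube}
|1-h_t|\le2\eps,\qquad -2\eps\le g_i-g_{(t-1)d}\le1+2\eps\quad\text{for }(t-1)d\le i\le td.
\end{equation}
Let $F$ be the set of characters $\{1,z_1,\bar z_1,\ldots,z_N,\bar z_N\}$, let $V$ be its linear span, and let $\Pi$ be the orthogonal projection of $L^2(H)$ onto $V$.

The event $B$ is rare for the Haar measure, but it is typical for the probability measure $\mu$ whose density is the Riesz product
$$
D=\prod_{i=1}^N(1+b\zeta_i),\qquad b=\frac1{\sigma\sqrt d}\le\frac13 .
$$
Each factor exceeds $1/2$. Since $\int(1+b\zeta_i)^4\le1+10b^2$ and $Nb^2=L\sigma^{-2}$, we have $\|D\|_4\lesssim1$. Here and below, norms and integrals refer to the Haar measure unless $\mu$ is indicated.

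\begin{lemma}\label{lem1}
Every $\ell\in V$ satisfies
$$
\|\ell\|_{L^4(\mu)}\le3\|\ell\|_{L^2(\mu)},\qquad \|\ell\|_4\le3\|\ell\|_2,\qquad \|\ell\|_2\lesssim\|\ell\|_{L^2(\mu)}.
$$
\end{lemma}

\begin{proof}
Write $\ell=a+\sum\ell_i$, where $\ell_i$ is a combination of $z_i$ and $\bar z_i$. Then $\|\ell_i\|_\infty\le\sqrt2\|\ell_i\|_2$. The functions $X_i=\ell_i-\int\ell_i\,d\mu$ are independent and centered with respect to $\mu$. Put $s_i^2=\int|X_i|^2d\mu$ and $s^2=\sum s_i^2$. As $1+b\zeta_i\ge1/2$, we have $s_i^2\ge\|\ell_i\|_2^2/2$, and so $|X_i|\le4s_i$. Expanding the fourth power, we obtain
$$
\int\Big|\sum X_i\Big|^4d\mu\le\sum\int|X_i|^4d\mu+3s^4\le19s^4.
$$
With $a'=\int\ell\,d\mu$, this gives
$$
\|\ell\|_{L^4(\mu)}\le|a'|+19^{1/4}s\le3(|a'|^2+s^2)^{1/2}=3\|\ell\|_{L^2(\mu)}.
$$
The same computation with $b$ replaced by $0$ proves the second inequality. The third one follows from the estimates $\sum\|\ell_i\|_2^2\le2s^2$ and
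$$
|a-a'|=b\,\Big|\sum\int\ell_i\zeta_i\Big|\le b\sqrt{2N}\,s\lesssim s.\qedhere
$$
\end{proof}

The next lemma is the main tool of the paper.

\begin{lemma}\label{lem2}
There exist smooth real functions $P_0,\ldots,P_L$ on $H$ which are invariant under $z\mapsto\bar z$, vanish outside $B$, and satisfy
$$
\Pi P_0=1,\qquad \Pi P_t=h_t\quad(1\le t\le L).
$$
Moreover, for $0\le t\le L$ and every character $\chi\ne1$ we have
$$
\|P_t\|_2\lesssim1,\qquad |\widehat P_t(\chi)|\lesssim d^{-1/2}.
$$
\end{lemma}

\begin{proof}
Choose a smooth function $\varphi\colon\R^N\to[0,1]$ which equals $1$ for $\|y\|_\infty\le\eps/2$, vanishes for $\|y\|_\infty\ge\eps$, and is $(4/\eps)$-Lipschitz in the norm $\|\cdot\|_\infty$. It is obtained by mollifying a piecewise linear function of $\|y\|_\infty$. Put
$$
\rho=\varphi\big((g_i-i/d)_{i=1}^N\big),\qquad W=\rho D.
$$
The function $W$ vanishes outside $B$. With respect to $\mu$, each $\zeta_i$ has mean $b$ and variance at most $2$. Thus $g_i$ has mean $i/d$, and Kolmogorov's maximal inequality gives
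$$
\mu\{\rho\ne1\}\le 8L\sigma^2\eps^{-2}<18^{-2}.
$$
By the Cauchy--Schwarz inequality and Lemma \ref{lem1}, for $\ell\in V$ we have
$$
\int(1-\rho)|\ell|^2d\mu\le\frac1{18}\|\ell\|_{L^4(\mu)}^2\le\frac12\|\ell\|_{L^2(\mu)}^2.
$$
Therefore $\int W|\ell|^2\gtrsim\|\ell\|_2^2$. It follows that the operator $\ell\mapsto\Pi(W\ell)$ is invertible on $V$, and its inverse has norm $\lesssim1$.

Let $\ell^{(0)},\ldots,\ell^{(L)}$ be the preimages of $1,h_1,\ldots,h_L$, and put $P_t=W\ell^{(t)}$. The operator commutes with complex conjugation and with the substitution $z\mapsto\bar z$, so the functions $P_t$ have the required symmetries. Since $\|h_t\|_2=\sigma$, we have $\|\ell^{(t)}\|_2\lesssim1$, and hence $\|P_t\|_2\le\|D\|_4\|\ell^{(t)}\|_4\lesssim1$.

It remains to estimate the coefficients. For $\chi\in F\setminus\{1\}$ the bound follows from the formula for $\Pi P_t$. For the other characters we use that $W$ depends weakly on each coordinate. Let $W_j$ be obtained by replacing $\zeta_j$ with $0$ in the definitions of $\rho$ and $D$. This changes every $g_i$ by at most $\sigma\sqrt{2/d}$ and removes the factor $1+b\zeta_j$. Hence $|W-W_j|\lesssim d^{-1/2}D$. The function $W_j$ does not depend on $z_j$, so
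\begin{equation}\label{infl}
\sum_{\gamma\text{ depends on }z_j}|\widehat W(\gamma)|^2\le\|W-W_j\|_2^2\lesssim d^{-1}.
\end{equation}
Let $\chi\notin F$, and choose $j$ such that $\chi$ depends on $z_j$. The characters $\chi\bar\eta$, $\eta\in F$, are distinct and non-constant, and all but at most one of them depend on $z_j$. To the exceptional one we apply \eqref{infl} with another coordinate. Consequently,
$$
|\widehat P_t(\chi)|\le\|\ell^{(t)}\|_2\Big(\sum_{\eta\in F}|\widehat W(\chi\bar\eta)|^2\Big)^{1/2}\lesssim d^{-1/2}.\qedhere
$$
\end{proof}

We return to the group $G$. For $j<q$, let $\Lambda_{j,q}$ be the set of indices of the characters $r_qw_n$ and $\bar r_qw_n$ with $n<m_j$. It consists of one or two intervals of length $m_j$ in $[m_{q-1},m_q)$. The next lemma is needed only for part (c) of Theorem \ref{th1}.

\begin{lemma}\label{lem3}
Let $\Lambda=\bigcup_q\Lambda_{j(q),q}$, where $q$ runs over a set of positive integers and $0\le j(q)<q$. Then for every shuffle $\tau$ along $\Lambda$ the system $\{w_{\tau(n)}\}$ is a basis in $L^p$, $1<p<\infty$, and satisfies \eqref{rdf}.
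\end{lemma}

\begin{proof}
We first argue as in \cite[Lemma 1]{Ts}. The Fourier projection onto $\Lambda$ is
$$
Qf=\sum_q\ \sum_{z\in\{r_q,\bar r_q\}}z\,\E_{j(q)}(\bar z\Delta_qf),
$$
and the inner sum equals $\Delta_qQf$. Burkholder's square function inequality and Stein's inequality $\|\{\E_{j_n}f_n\}\|_{L^p(\ell^2)}\le C_p\|\{f_n\}\|_{L^p(\ell^2)}$ show that $Q$ is bounded on $L^p$ for $1<p<\infty$.

Write $P_I$ for the Fourier projection onto a set $I$. Since $\tau$ is a shuffle, pairwise disjoint intervals $I_s$ give rise to two families $\{I_s'\}$ and $\{I_s''\}$, each consisting of pairwise disjoint intervals, such that
\begin{equation}\label{split}
P_{\tau(I_s)}f=P_{I_s'}Qf+P_{I_s''}(f-Qf).
\end{equation}
Thus \eqref{rdf} for $\tau$ follows from \eqref{rdf} for the standard order. The projections onto intervals are uniformly bounded on $L^p$, $1<p<\infty$, by Young's theorem \cite{Young}. By \eqref{split}, so are the partial sum operators of the rearranged system.
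\end{proof}

For a bounded Vilenkin system the Fourier series of every $f\in L^p$, $p>1$, converges almost everywhere \cite{Gos}. Applying this to $Qf$ and $f-Qf$, we see that the shuffles in Lemma \ref{lem3} preserve this property too.

\section{Proof of Theorem 1}

We write the series down in stages, each consisting of finitely many polynomials called blocks. Inside a block the terms are taken in the order of increasing indices, zero terms included. We put $\|f\|_A=\sum_n|\widehat f(n)|$. Any part of a block $f$ is bounded everywhere by $\|f\|_A$.

\subsection{The construction of the series}

Before stage $k\ge0$ we have an integer $j_k$, and both the coefficients $c_n$ and the set $\Lambda$ are defined on $[0,m_{j_k})$. Some of these terms have been written down, including all those with indices in $\Lambda$. Their sum is denoted by $S_k$. The remaining indices exceed all written indices outside $\Lambda$. They are divided into $L=L_k\ge1$ successive groups, which form the \emph{waiting blocks} $u_1,\ldots,u_L$. Thus
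$$
T_k:=\sum_{n<m_{j_k}}c_nw_n=S_k+u_1+\ldots+u_L.
$$
We also have a set $K_k\subset K_{k-1}$ determined by the first $j_k$ coordinates, and the following conditions hold:
\begin{enumerate}
\item[(A)] $T_k=0$ outside $K_k$, and $|S_k|\le2^{-k}$ on $K_k$;
\item[(B)] $\|u_t\|_A\le2^{-k}$ for $1\le t\le L$;
\item[(C)] $S_k,u_1,\ldots,u_L$ vanish outside $K_{k-1}$.
\end{enumerate}
We start with $j_0=0$, $S_0=0$, one waiting block $u_1=1$, and $K_0=K_{-1}=G$. In particular, $c_0=1$ and $0\notin\Lambda$.

To perform stage $k$, put $\eps=1/(8L)$ and
$$
v_1=(S_k+u_1)\mathbf 1_{K_k},\qquad v_t=u_t\mathbf 1_{K_k}\quad(2\le t\le L).
$$
These are functions of the first $j_k$ coordinates, and $|v_t|\le2^{1-k}$. Take a large $d$ and integers $j_k<q_1<\ldots<q_N$, where $N=Ld$. Set $j_{k+1}=q_N$. We apply Lemma \ref{lem2} with $z_i=r_{q_i}$ and regard all functions from that lemma as functions on $G$. Define
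\begin{equation}\label{step}
T_{k+1}=T_kP_0-\sum_{t=1}^Lv_tP_t,\qquad K_{k+1}=\{x\in K_k:\ z(x)\in B\}.
\end{equation}
Expanding the functions $P_t$ in characters, we get
\begin{equation}\label{expand}
T_{k+1}=T_k+\sum_{i=1}^Ny_i+\sum_{\chi\notin F}U_\chi\,\chi,
\end{equation}
where
\begin{equation}\label{blocks}
y_i=-\frac{\sigma}{\sqrt d}\,v_t\zeta_i\quad\text{for }(t-1)d<i\le td,\qquad U_\chi=\widehat P_0(\chi)T_k-\sum_{t=1}^L\widehat P_t(\chi)v_t.
\end{equation}
Every character $\chi$ of the new coordinates has the form $w_{lm_{j_k}}$. Its product with a function of the first $j_k$ coordinates has spectrum in $[lm_{j_k},(l+1)m_{j_k})$. Hence the summands in \eqref{expand} have disjoint spectra, and the old coefficients do not change.

The spectrum of $y_i$ lies in $\Lambda_{j_k,q_i}$. We add these $N$ sets to $\Lambda$ and take them as the index sets of the blocks $y_i$. The other intervals $[lm_{j_k},(l+1)m_{j_k})$ in $[m_{j_k},m_{j_{k+1}})$, in increasing order, carry the new waiting blocks. Each of these blocks is either zero or one of the functions $U_\chi\chi$. At stage $k$ we write down
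\begin{equation}\label{order}
u_1,\ y_1,\ldots,y_d,\quad u_2,\ y_{d+1},\ldots,y_{2d},\quad\ldots,\quad u_L,\ y_{(L-1)d+1},\ldots,y_{Ld}.
\end{equation}

Now we choose the parameters. By Lemma \ref{lem2}, there is a constant $C_k$, independent of $d$ and of the numbers $q_i$, such that
$$
\|y_i\|_A\le C_kd^{-1/2},\qquad\|U_\chi\|_A\le C_kd^{-1/2},\qquad\|T_{k+1}\|_2\le C_k.
$$
It follows that
\begin{equation}\label{psi}
\sum_{m_{j_k}\le n<m_{j_{k+1}}}\psi(|c_n|)\le C_k^2\sup_{0<t\le C_kd^{-1/2}}\frac{\psi(t)}{t^2}.
\end{equation}
Fix $d$ so large that both $C_kd^{-1/2}$ and the right hand side of \eqref{psi} are at most $2^{-k-1}$. Then (B) holds for $k+1$. The stage adds at most $2Nm_{j_k}$ elements to $\Lambda$, and none of them is less than $m_{q_1-1}$. We choose $q_1$ so large that
\begin{equation}\label{thin}
\omega(m_{q_1-1})\ge(2N+1)m_{j_k}.
\end{equation}

After a complete block from \eqref{order}, the partial sum of the series is
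\begin{equation}\label{sigma}
\Sigma_{t,i}=S_k+u_1+\ldots+u_t+y_1+\ldots+y_i,\qquad (t-1)d\le i\le td.
\end{equation}
On $K_k$ it equals
$$
\sum_{s<t}v_s(1-h_s)+v_t\big(1-g_i+g_{(t-1)d}\big).
$$
The last of these sums is $S_{k+1}=T_k+\sum_i y_i$, which equals $\sum_{s=1}^Lv_s(1-h_s)$ on $K_k$. By \eqref{tube},
\begin{equation}\label{small}
|S_{k+1}|\le2\eps L\cdot2^{1-k}=2^{-k-1},\qquad|\Sigma_{t,i}|\le3\cdot2^{-k}\qquad\text{on }K_{k+1}.
\end{equation}
The functions $T_k$ and $v_t$ vanish outside $K_k$, and the functions $P_t$ vanish when $z(x)\notin B$. So $T_{k+1}=0$ outside $K_{k+1}$, while $S_{k+1}$ and all $U_\chi$ vanish outside $K_k$. This proves (A) and (C) for $k+1$ and finishes the induction.

\subsection{Completion of the proof}

Every index is written exactly once. The blocks $y_i$ run through $\Lambda$ in increasing order, and the waiting blocks run through its complement in increasing order. Hence the resulting permutation $\tau$ is a shuffle along $\Lambda$. Properties (a), (b) and (c) follow from \eqref{psi}, \eqref{thin} and Lemma \ref{lem3}, respectively.

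Every block in \eqref{order} has $A$-norm at most $2^{-k}$. Therefore a partial sum that ends during stage $k$ differs from $S_k$, or from one of the sums $\Sigma_{t,i}$, by at most $2^{-k}$ everywhere on $G$.

Fix $x\in G$. If $x$ belongs to all the sets $K_k$, then by (A) and \eqref{small} every such partial sum has modulus at most $4\cdot2^{-k}$ at $x$. Otherwise $x\notin K_{k-1}$ for all large $k$. For these $k$, the functions $S_k$, $u_t$ and $y_i$ all vanish at $x$, so the partial sum has modulus at most $2^{-k}$ there. In both cases the series converges to zero at $x$, and Theorem \ref{th1} is proved.

\section{The trigonometric case}

Let $\T=\R/2\pi\Z$. A permutation of $\Z_+$ rearranges the trigonometric system, the functions $\cos nx$ and $\sin nx$ being kept together.

\begin{theorem}\label{th2}
There exist a set $\Lambda\subset\Z_+$, a shuffle $\tau$ along $\Lambda$ and real numbers $c_n$ with $c_0\ne0$ such that
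$$
\sum_{n=0}^\infty c_{\tau(n)}\cos\tau(n)x=0\qquad\text{for every }x\in\T.
$$
One can ensure in addition that $\sum\psi(|c_n|)<\infty$, that $\#(\Lambda\cap[0,R])\le\omega(R)$ for all $R\ge0$, and that the rearranged trigonometric system is a basis in $L^p(\T)$, $1<p<\infty$, and satisfies the analogue of \eqref{rdf}.
\end{theorem}

Two changes in the argument are needed. A non-zero polynomial cannot vanish on an arc, so we work with smooth functions and collect the tails of their Fourier series in an absolutely convergent error term. We also need a substitute for multiplication by $\mathbf 1_{K_k}$. It is provided by the following lemma, which is in the spirit of \cite{KO}. We denote by $D_df$ the partial Fourier sum of $f$ over the frequencies in $[-d,d]$. A set is called symmetric if it is invariant under $x\mapsto-x$.

\begin{lemma}\label{lem4}
Let $K$ be either $\T$ or a symmetric finite union of disjoint non-degenerate closed arcs, and let $O\supset K$ be open. Let $f$ be a smooth real even function and $\eps>0$. There is a constant $C$ such that for every sufficiently large $d$ one can find a smooth real even function $a$, vanishing outside $K$, with
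$$
\|a\|_\infty\le C,\qquad\|a\|_A\le C\log d,
$$
$$
|D_da-f|\le\eps\ \text{ on }K,\qquad|D_da|\le C/d\ \text{ outside }O.
$$
\end{lemma}

\begin{proof}
If $K=\T$, take $a=f$. Otherwise let $\kappa(y)=\sin y/(\pi y)$; convolutions with $\kappa$ on $\R$ are understood as improper integrals. Fix $\delta>0$ with $2\delta\|f\|_\infty<\eps$. We first find a smooth real function $\phi$, equal to $0$ on $(-\infty,0]$ and to $1$ near $+\infty$, such that
\begin{equation}\label{edge}
|\kappa*\phi-1|\le\delta\quad\text{on }[0,\infty).
\end{equation}
Let $\phi_0$ be any smooth real function equal to $0$ on $(-\infty,0]$ and to $1$ near $+\infty$. Since $\kappa*\phi_0\to1$ at $+\infty$, some translate $\phi_1=\phi_0(\cdot+R)$ satisfies \eqref{edge} with $\delta/2$. The function $\kappa*(\phi_1-\phi_0)$ belongs to the space $PW$ of $L^2$ functions with spectrum in $[-1,1]$.

The functions $\kappa*\eta$ with $\eta\in C_c^\infty(0,\infty)$ are dense in $PW$. Indeed, an element of $PW$ orthogonal to all of them vanishes on $(0,\infty)$ and is analytic. On $PW$ the $L^2$ norm dominates the uniform norm. So there is such an $\eta$, which we may take real, with $\|\kappa*(\eta-\phi_1+\phi_0)\|_\infty\le\delta/2$. Then $\phi=\phi_0+\eta$ satisfies \eqref{edge}.

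Let $d'=d+1/2$. For an arc $I=[\alpha,\beta]$ of $K$ put
$$
\theta_I(s)=\phi(d'(s-\alpha))+\phi(d'(\beta-s))-1.
$$
For large $d$ this function vanishes outside $I$, so it can be regarded as a function on $\T$. We take $a=f\sum_I\theta_I$. This function is even, and $\|a\|_\infty+\|a'\|_1\le C$, $\|a''\|_1\le Cd$. Hence $|\widehat a(n)|\le C\min(1,|n|^{-1},d|n|^{-2})$, which gives the bound for $\|a\|_A$.

Consider the Dirichlet integral
$$
D_da(x)=\sum_I\int_I f(s)\theta_I(s)\,\frac{\sin d'(x-s)}{2\pi\sin((x-s)/2)}\,ds.
$$
The variations of the functions $\theta_I$ are bounded uniformly in $d$. Integration by parts shows that an arc at a distance bounded below from $x$ contributes $O(1/d)$. This proves the estimate outside $O$. For $x\in I$, it disposes of all arcs except $I$. The function
$$
\frac{f(s)}{2\sin((x-s)/2)}-\frac{f(x)}{x-s}
$$
is smooth on $I\times I$, so one more integration by parts gives, uniformly for $x\in I$,
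$$
D_da(x)=f(x)\big[(\kappa*\phi)(d'(x-\alpha))+(\kappa*\phi)(d'(\beta-x))-1\big]+O(1/d).
$$
It remains to apply \eqref{edge}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We first construct an auxiliary series $\sum c_n'\cos nx$. Before stage $k$ its coefficients are defined for $n\le N_k$. The terms not yet written form waiting blocks $u_1,\ldots,u_L$, as in Section 3. Now $S_k$ denotes the sum of the written terms \emph{and} of smooth real even error functions $e_0,\ldots,e_{k-1}$. Again $T_k=S_k+u_1+\ldots+u_L$. We have symmetric open sets $O_k\subset O_{k-1}$, and the following conditions hold:
\begin{enumerate}
\item[(A$'$)] $\supp T_k\subset O_k$, and $|S_k|\le2^{-k}$ on $O_k$;
\item[(B$'$)] $\|u_t\|_A\le2^{-k}$ for $1\le t\le L$;
\item[(C$'$)] $|S_k+u_1+\ldots+u_t|\le2^{-k}$ outside $O_{k-1}$ for $0\le t\le L$.
\end{enumerate}
Initially $N_0=0$, $S_0=0$, $L=1$, $u_1=1$ and $O_0=O_{-1}=\T$.

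\emph{The new blocks.} Put $\eps=2^{-k}/(32L)$, $f_1=S_k+u_1$, and $f_t=u_t$ for $t\ge2$. Choose $K$ as in Lemma \ref{lem4} with $\supp T_k\subset K\subset O_k$. For large $d$, let $a_t$ be the function given by that lemma for $f_t$ and $O_k$, and let $v_t=D_da_t$. Apply Lemma \ref{lem2} with the same $d$, all $N=Ld$ factors of $H$ being full circles. On $\T\times H$ define
$$
\Phi(x,z)=T_k(x)P_0(z)-\sum_{t=1}^La_t(x)P_t(z)=T_k(x)+\sum_{\alpha\in\Z^N\setminus\{0\}}U_\alpha(x)z^\alpha.
$$
All functions $U_\alpha$ vanish outside $K$. Define $y_i$ by \eqref{blocks}. It is exactly the part of the Fourier series of $\Phi$ with $z^\alpha\in\{z_i,\bar z_i\}$ and with $x$-frequencies in $[-d,d]$. By Lemmas \ref{lem2} and \ref{lem4}, there is a constant $C_k$ independent of $d$ such that
$$
\|\Phi\|_2\le C_k,\qquad\|U_\alpha\|_A\le C_kd^{-1/2}\log d,\qquad\sum_{i=1}^N|y_i|\le C_kd^{-1/2}\ \text{ for }x\notin O_k.
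$$
We fix $d$ so large that
\begin{equation}\label{choice}
2\|U_\alpha\|_A\le2^{-k-1}\ \text{ for all }\alpha\ne0,\qquad\sum_{i=1}^N|y_i|\le2^{-k-4}\ \text{ for }x\notin O_k.
\end{equation}
As in \eqref{psi}, we also require that $\sum\psi(4|c|)\le2^{-k}$, where $c$ runs over the Fourier coefficients of $\Phi-T_k$.

The function $\Phi$ is smooth. So there is $M\ge d$ such that the coefficients of $\Phi-T_k$ outside the box $[-M,M]^{N+1}$ have total modulus at most $2^{-k-4}$. Take an integer $\lambda>4(M+N_k)$, substitute $z_j=e^{i\lambda^jx}$ for $1\le j\le N$, and put
$$
T_{k+1}(x)=\Phi(x,z(x)).
$$
Let $e_k$ be the contribution to $T_{k+1}-T_k$ of the coefficients outside the box. Then $\|e_k\|_A\le2^{-k-4}$. Both $T_{k+1}$ and $e_k$ are smooth, real and even.

For $\alpha\in[-M,M]^N\setminus\{0\}$, the numbers $\langle\alpha\rangle=\sum_j\alpha_j\lambda^j$ are distinct non-zero multiples of $\lambda$. Thus the polynomials $(D_MU_\alpha)z^\alpha$ have spectra in the disjoint intervals $[\langle\alpha\rangle-M,\langle\alpha\rangle+M]$, which miss $[-N_k,N_k]$. Combining $\alpha$ with $-\alpha$, we obtain real cosine polynomials. They define the new coefficients $c_n'$. Let $N_{k+1}$ be the largest endpoint of these intervals, and put $c_n'=0$ for the other $n\in(N_k,N_{k+1}]$.

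We add to $\Lambda$ the intervals $[\lambda^i-d,\lambda^i+d]$, which carry the blocks $y_i$. Their total size does not depend on $\lambda$, so the bound $\#(\Lambda\cap[0,R])\le\omega(R)$ is preserved if $\lambda$ is large. The cosine polynomials just described, with the $y_i$ removed, are the new waiting blocks. They are taken in increasing order of frequencies, and the zero terms in each gap are attached to the next block. At stage $k$ we write down the sequence \eqref{order}, and so
$$
S_{k+1}=T_k+\sum_{i=1}^Ny_i+e_k.
$$

\emph{Verification of the conditions.} The first inequality in \eqref{choice} gives (B$'$) for $k+1$, and also $\|y_i\|_A\le2^{-k-1}$. Outside $O_k$ the functions $T_k$ and $U_\alpha$ vanish. There, the sum of $|D_MU_\alpha|$ over the retained $\alpha$ is at most $2^{-k-4}$ by the choice of $M$. Hence $|S_{k+1}|$ plus the sum of the moduli of all new waiting blocks is at most
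$$
2\sum_i|y_i|+|e_k|+2^{-k-4}\le2^{-k-2}
$$
outside $O_k$. This gives (C$'$) for $k+1$.

If $x\in\supp T_{k+1}$, then $x\in K$ and $z(x)\in B$. At such a point $|f_s|\le2^{1-k}$ and $|v_s-f_s|\le\eps$, so \eqref{tube} gives $|f_s-v_sh_s|\le6\eps$. The sums \eqref{sigma} now equal
$$
\Sigma_{t,i}=\sum_{s<t}(f_s-v_sh_s)+f_t-v_t\big(g_i-g_{(t-1)d}\big).
$$
Also, $S_{k+1}=\sum_{s=1}^L(f_s-v_sh_s)+e_k$. Since $6\eps L<2^{-k-2}$, we conclude that
\begin{equation}\label{small2}
|S_{k+1}|<2^{-k-1},\qquad|\Sigma_{t,i}|<7\cdot2^{-k}\quad\text{for all }t,i
\end{equation}
on $\supp T_{k+1}$. Let $O_{k+1}$ be the set of points of $O_k$ at which the finitely many inequalities \eqref{small2} hold. It is open and symmetric, and (A$'$) holds for $k+1$.

\emph{Convergence.} As before, the order obtained is a shuffle $\tau$ along $\Lambda$. If $x$ lies in every $O_k$, then $S_k(x)$ and all $\Sigma_{t,i}(x)$ are $O(2^{-k})$ by (A$'$) and \eqref{small2}. Otherwise $x\notin O_{k-1}$ for large $k$, and the same bound follows from (C$'$) and \eqref{choice}. A partial sum ending during stage $k$, with $e_0+\ldots+e_{k-1}$ added to it, differs from one of these functions by at most $2^{-k}$. Therefore
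$$
\sum_{n=0}^\infty c'_{\tau(n)}\cos\tau(n)x=-\sum_{k=0}^\infty e_k(x)\qquad\text{for every }x.
$$
Write $\sum_ke_k(x)=\sum_n c_n''\cos nx$. We have $\sum|c_n''|\le1/8$, so this series converges to the same function in every order. The coefficients $c_n=c_n'+c_n''$ thus give a series that converges to zero everywhere in the order $\tau$. Here $c_0\ge7/8$, and $\sum\psi(|c_n|)<\infty$ because $\psi(|c_n|)\le\psi(2|c_n'|)+\psi(2|c_n''|)$.

Finally, the intervals that form $\Lambda$ have a bounded number of endpoints in each $[2^j,2^{j+1})$. By the Marcinkiewicz multiplier theorem, the projection onto $\Lambda\cup(-\Lambda)$ is bounded on $L^p(\T)$, $1<p<\infty$. The last assertions of the theorem now follow from \eqref{split}, M.~Riesz's theorem on partial sums, and Rubio de Francia's inequality \cite{RdF}.
\end{proof}

\section{Related open problems}

It would be interesting to describe the sets $\Lambda$ for which some shuffle destroys uniqueness. By Theorem \ref{th1}, no bound on the growth of the counting function of an infinite set $\Lambda$ rules this out. On the other hand, the intervals $\Lambda_{j_k,q_i}$ in our construction become longer and longer, and the next statement shows that this is necessary.

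\begin{prop}
Let $\Lambda\subset\bigcup_{q>J}\Lambda_{J,q}$ for a fixed $J$, and let $\tau$ be a shuffle along $\Lambda$. If $\sum c_{\tau(n)}w_{\tau(n)}=0$ everywhere on $G$, then all $c_n$ are zero.
\end{prop}

\begin{proof}
Let $T_k=\sum_{n<m_k}c_nw_n$. Let $\Sigma_k$ be the shortest partial sum of the rearranged series that includes all indices in $[0,m_k)\setminus\Lambda$. Then $\Sigma_k\to0$ everywhere.

Fix $\eps>0$ and a cylinder $I_0$ determined by the first $J$ coordinates. By Baire's theorem there is a cylinder $I\subset I_0$, determined by the first $J'\ge J$ coordinates, on which $|\Sigma_k|\le\eps$ for all large $k$. For fixed $k$ and large $l$ we have $T_k=\E_k\Sigma_l$. So $|T_k|\le\eps$ on $I$ for $k\ge J'$.

For large $k$ the spectrum of $\Sigma_k-T_k$ lies in $\Lambda\cap[m_{J'},\infty)$. This function then does not depend on the coordinates $J+1,\ldots,J'$. Thus the bound $|\Sigma_k-T_k|\le2\eps$ extends from $I$ to $I_0$, and we conclude that $T_k\to0$ everywhere.

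If some $T_k$ were non-zero, the martingale property would give nested cylinders along which $|T_k|$ stays positive and does not decrease. Their common point would contradict this convergence.
\end{proof}

Our shuffles move the elements of $\Lambda$ very far forward. We do not know whether uniqueness can fail when $\tau(n)/n$ is bounded above and away from zero, or when $\tau(n)/n\to1$. For Vilenkin systems, uniqueness on $G$ survives every permutation that preserves all the intervals $[m_k,m_{k+1})$, by the last step of the proof above. We do not know whether Cantor's theorem survives every permutation of the trigonometric system within dyadic blocks.

\end{document}
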